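\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\se}{\subseteq}
\newcommand{\inv}{^{-1}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\bnd}{\partial}
\newcommand{\prob}{\mathrm{P}}
\newcommand{\cont}{\mathrm{C}}
\newcommand{\cs}{\mathrm{C}^*}
\newcommand{\OO}{\mathcal{O}_2}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CAR}{M_{2^\infty}}
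\newcommand{\cc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Prim}{\mathrm{Prim}}

\title[Uniqueness of boundaries and of envelopes]{Uniqueness of Furstenberg boundaries\\ and of injective envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all countable non-amenable groups have the same Furstenberg boundary, with the same orbits outside a meagre set. The underlying space is the Gleason cover of the Cantor cube of weight continuum. The non-commutative counterpart also holds: all separable prime antiliminal $\cs$-algebras have the same injective envelope. We then establish Ozawa's conjecture for every separable exact antiliminal $\cs$-algebra, and hence for every separable simple exact one: there is a nuclear algebra between it and its injective envelope. For pairs of groups, on the other hand, we exhibit a Furstenberg boundary of a quite different nature.
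\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let a group $G$ act by homeomorphisms on a compact Hausdorff space $X$, and write $\prob(X)$ for the space of probability measures on $X$. One calls $X$ a \textbf{$G$-boundary} if the orbit closure of every measure contains every Dirac mass. Furstenberg~\cite{Furstenberg} proved that there is a $G$-boundary $\bnd(G)$ which maps equivariantly onto all others. This \textbf{Furstenberg boundary} is a point exactly when $G$ is amenable.

Monod~\cite{Monod} extended the construction to pairs $H<G$ and identified the resulting space $\bnd(G,H)$ in several situations. For instance, it is the Stone--\v{C}ech compactification $\beta(G/H)$ when $G$ is discrete and $H$ is malnormal and non-amenable. The original case $H=1$ has been more elusive. If $G$ is countable and non-amenable, then $\bnd(G)$ is extremally disconnected and not metrisable~\cite{KK}, but to our knowledge it has not been identified for any such group.

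Our first result is that there is only one space to identify, even if we keep track of its partition into orbits.

\begin{thm}\label{thm:bnd}
Let $G$ and $G'$ be any two countable non-amenable groups. There is a homeomorphism $\phi\colon \bnd(G')\to\bnd(G)$ such that $\phi(G'y)=G\phi(y)$ for all $y$ in a dense $G_\delta$ subset of $\bnd(G')$.
\end{thm}

Neither freeness of the actions nor exactness of the groups is assumed. It was known that a group acts on the Furstenberg boundary of any normal subgroup~\cite{BKKO}, and more generally of any commensurated subgroup~\cite{LS}. In Theorem~\ref{thm:bnd} the two groups are unrelated. What replaces an algebraic relation between them is the generic orbit equivalence theorem of Sullivan--Weiss--Wright~\cite{SWW} for \emph{Polish} spaces.

We are now free to compute the boundary with a group of our choice. Recall that the \textbf{Gleason cover} of a compact space is the Stone space of its algebra of regular open sets, and let $\cc=2^{\aleph_0}$.

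\begin{cor}\label{cor:gleason}
The Furstenberg boundary of every countable non-amenable group is homeomorphic to the Gleason cover of $\{0,1\}^\cc$.
\end{cor}

In particular it is never the Gleason cover of a metrisable boundary. The analogue of Corollary~\ref{cor:gleason} for universal minimal flows is due to Glasner--Tsankov--Weiss--Zucker~\cite{GTWZ}. Like theirs, our proof ends with a theorem of Balcar--B{\l}aszczyk~\cite{BB}.

\bigskip
Boundary theory has a non-commutative side. Hamana~\cite{Hamana79} associated to every $\cs$-algebra $A$ its \textbf{injective envelope} $I(A)$, the smallest injective $\cs$-algebra containing $A$. Kalantar--Kennedy~\cite{KK} recognised $\cont(\bnd(G))$ as the equivariant injective envelope of $\CC$, and it sits inside $I(\cs_r(G))$ by~\cite{Hamana85}. It is in the same framework that Bearden--Kalantar~\cite{BK} obtained boundaries for pairs of discrete groups. Theorem~\ref{thm:bnd} thus raises the question of how much $I(A)$ depends on $A$.

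There are two obvious sources of variety, namely a centre and a type~I part. To exclude them, recall that $A$ is \textbf{prime} if any two non-zero ideals intersect non-trivially, and \textbf{antiliminal} if it has no non-zero commutative hereditary subalgebra. Nothing else needs to be excluded.

\begin{thm}\label{thm:env}
All separable prime antiliminal $\cs$-algebras have isomorphic injective envelopes. They also have isomorphic regular monotone completions.
\end{thm}

The \textbf{regular monotone completion} $\ol A$ of Wright~\cite{Wright} and Hamana~\cite{Hamana81} is an intermediate algebra $A\se\ol A\se I(A)$; its definition is recalled in Section~\ref{sec:peak}. For $A$ as above, $\ol A$ and $I(A)$ are known to be $\mathrm{AW}^*$-factors of type~III. We are not aware of an earlier uniqueness theorem for either of them, and refer to~\cite{SW} for the background.

\begin{exam}
Theorem~\ref{thm:env} applies to every infinite-dimensional simple unital separable algebra, and to every separable algebra that is weakly dense in a factor without minimal projections. Thus the CAR algebra $\CAR$, the Cuntz algebra $\OO$, the irrational rotation algebras and the reduced algebras of all countably infinite ICC groups have the same injective envelope. The groups may be amenable or not, exact or not.
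\end{exam}

One might suspect that the two objects of Theorem~\ref{thm:env} coincide. They do not.

\begin{prop}\label{prop:notinj}
If $A$ is separable, prime and antiliminal, then $\ol A$ is not injective.
\end{prop}

\medskip
We come to the problem which motivated~\cite{KK}. By Kirchberg's theorem~\cite{KP}, every separable exact $\cs$-algebra embeds into a nuclear one. Ozawa~\cite{Ozawa} conjectured that the embedding can be made tight: \emph{for every exact $A$, there should be a nuclear $\cs$-algebra $N$ with $A\se N\se I(A)$}. He proved this for the reduced algebras of free groups. Kalantar--Kennedy proved it for $A=\cs_r(G)$ with $G$ any exact discrete group, taking $N=\cont(\bnd(G))\rtimes_r G$. In both cases $N$ comes from a boundary action. The next result needs no group at all.

\begin{thm}\label{thm:ozawa}
Let $A$ be a separable exact antiliminal $\cs$-algebra. Then there is a nuclear $\cs$-algebra $N$ with
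\begin{equation*}
A\se N\se I(A).
\end{equation*}
One can take $N=\cont(X)\otimes\OO$ for a totally disconnected compact metrisable space $X$, and $N=\OO$ if $A$ is prime.
\end{thm}

A simple algebra which is not antiliminal consists of compact operators and is therefore already nuclear. Hence:

\begin{cor}
Ozawa's conjecture holds for all separable simple exact $\cs$-algebras.\qed
\end{cor}

The proof shows that, for $A$ prime, a \emph{generic} embedding of $A$ into $\OO$ is tight. We do not settle the conjecture for algebras with a non-zero type~I ideal, nor for non-separable algebras.

\medskip
Finally, we return to pairs. Monod's theorem on malnormal subgroups shows that Theorem~\ref{thm:bnd} does not extend to $\bnd(G,H)$. It is not even true that his examples and Corollary~\ref{cor:gleason} exhaust the possibilities for countable groups: a \emph{measurable} boundary can occur.

\begin{prop}\label{prop:pair}
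Let $p$ be a prime, $G=\SL_3(\ZZ[1/p])$ and $H=\SL_3(\ZZ)$. Then $\bnd(G,H)$ is the Gelfand spectrum of $L^\infty(F)$, where $F$ is the variety of complete flags in $\QQ_p^3$.
\end{prop}

Unlike $\bnd(G)$ and $\beta(G/H)$, this space has no countable dense subset.

\section{Changing the group}

In this section all groups are countable and discrete. We use the following known facts.

\begin{enumerate}[(a)]
\item There is at most one continuous $G$-map from a $G$-boundary to another~\cite[\S4]{Furstenberg}.
\item The space $\bnd(G)$ is extremally disconnected. By Frol\'{\i}k's theorem, the fixed point set of each $g\in G$ is therefore clopen; see~\cite[\S\S2--3]{BKKO}.
\item An extremally disconnected compact space is the Stone--\v{C}ech compactification of each of its dense subspaces~\cite[6M]{GJ}.
\item Let two countable groups act by homeomorphisms on perfect Polish spaces, each with a dense orbit. Then there is a homeomorphism between invariant dense $G_\delta$ subsets which maps orbits onto orbits~\cite[\S1]{SWW}.
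\end{enumerate}

In order to apply~(d), we need a metrisable boundary which sees all stabilisers.

\begin{lem}\label{lem:factor}
If $G$ is non-amenable, there is a perfect metrisable $G$-boundary $X$ such that the $G$-map $\pi\colon\bnd(G)\to X$ is injective on every orbit.
\end{lem}

\begin{proof}
By~(b), the set of points moved by $g\in G$ is compact. It is thus covered by finitely many clopen sets $U$ with $gU\cap U=\varnothing$. As $g$ varies, these sets and their translates generate a countable invariant Boolean algebra. Let $X$ be its Stone space. It is a quotient of $\bnd(G)$, hence a boundary, and $gy\neq y$ implies $\pi(gy)\neq\pi(y)$.

Since $G$ is non-amenable, $\bnd(G)$ has no finite orbit. Thus $X$ is infinite, and it is perfect by minimality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bnd}]
Write $Y=\bnd(G)$ and $Y'=\bnd(G')$, and let $\pi\colon Y\to X$ and $\pi'\colon Y'\to X'$ be given by Lemma~\ref{lem:factor}. By~(d), there is a Polish space $X_0$ which is an invariant dense $G_\delta$ subset of both $X$ and $X'$, and on which $G$ and $G'$ have the same orbits.

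Given $g'\in G'$, the closed sets $\{x\in X_0: g'x=gx\}$, for $g\in G$, cover $X_0$. By Baire's theorem their interiors cover a dense open subset. After shrinking $X_0$ we can thus assume that each element of either group coincides, near each point of $X_0$, with an element of the other group.

\smallskip
We first let $G'$ act on $Y$. The $G_\delta$ set $Y_0=\pi\inv(X_0)$ is non-empty and $G$-invariant, hence dense. For $y\in Y_0$, define $g'y$ as the unique point of $Gy$ lying above $g'\pi(y)$. This is an action of $G'$ on $Y_0$ with the same orbits as $G$. It is an action by homeomorphisms, since each $g'$ is locally given by elements of $G$. By~(c) it extends to $Y$. For the same reason, the map $Y_0\to X_0\se X'$ extends to a continuous $G'$-map $\sigma\colon Y\to X'$.

We note that
\begin{equation}\label{eq:fibre}
\sigma\inv(x)=\pi\inv(x)\qquad\text{for all } x\in X_0.
\end{equation}
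Indeed, suppose $\sigma(y)=x$ and let $(y_i)$ be a net in $Y_0$ tending to $y$. Then $\pi(y_i)=\sigma(y_i)$ tends to $x$ in $X_0$, so that $\pi(y)=x$. The other inclusion holds by definition.

\smallskip
We claim that $Y$ is a $G'$-boundary. Let $\mu\in\prob(Y)$ and pick $x\in X_0$. Since $X'$ is a $G'$-boundary, compactness provides $\nu\in\ol{G'\mu}$ with $\sigma_*\nu=\delta_x$. By~\eqref{eq:fibre}, the measure $\nu$ is supported on $\pi\inv(x)$. Each $g\in G$ coincides on this entire fibre with some $g'\in G'$, namely with any $g'$ such that $g'x=gx$. Therefore
\begin{equation*}
\ol{G'\mu}\ \supseteq\ \ol{G'\nu}\ \supseteq\ \ol{G\nu},
\end{equation*}
and the last set contains all Dirac masses. This proves the claim.

\smallskip
By universality, there is a $G'$-map $\phi\colon Y'\to Y$, and $\sigma\circ\phi=\pi'$ by~(a). In view of~\eqref{eq:fibre}, it maps the fibre of $Y'$ above $x\in X_0$ into the fibre of $Y$ above $x$.

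By symmetry, $G$ also acts on $Y'$. If $g\in G$ and $g'\in G'$ satisfy $gx=g'x$, then they agree on both of these fibres. Hence $\phi$ is $G$-equivariant above $X_0$, and so everywhere by density. Exchanging the roles of the groups, we obtain a map $\psi\colon Y\to Y'$ which is likewise equivariant for both. Now~(a) shows that $\phi\psi$ and $\psi\phi$ are the identity. Thus $\phi$ is a homeomorphism, and it maps orbits onto orbits above $X_0$.
\end{proof}

A \textbf{$\pi$-base} of a space is a family of non-empty open sets such that every non-empty open set contains one of them. The least cardinal of a $\pi$-base is the \textbf{$\pi$-weight}. Balcar and B{\l}aszczyk~\cite{BB} proved that if a countable group acts minimally on a compact space of infinite $\pi$-weight $\kappa$, then this space has the same algebra of regular open sets as $\{0,1\}^\kappa$.

\begin{proof}[Proof of Corollary~\ref{cor:gleason}]
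Being extremally disconnected, $\bnd(G)$ is its own Gleason cover. By Theorem~\ref{thm:bnd} and~\cite{BB}, it suffices to find \emph{one} countable group $G$ for which $\bnd(G)$ has $\pi$-weight $\cc$. The upper bound is automatic, since a separable compact space has weight at most $\cc$.

Let the free group $F_2$ act on its space of ends $E$, which is an $F_2$-boundary and a Cantor set. The topological group $F_2^{\,\cc}$ acts continuously on $Z=E^\cc\cong\{0,1\}^\cc$. Any finitely many marginals of a measure on $Z$ can be contracted, one after the other, to prescribed points. By compactness, $Z$ is a boundary for $F_2^{\,\cc}$, and hence for every dense subgroup. By the Hewitt--Marczewski--Pondiczery theorem there is a countable dense subgroup $G$.

We thus have a $G$-map from $\bnd(G)$ onto $Z$; in particular $G$ is non-amenable. The image of a non-empty open set has non-empty interior, because finitely many of its translates cover $Z$. Therefore a $\pi$-base of $\bnd(G)$ yields a $\pi$-base of $Z$ which is no larger. Since $Z$ has $\pi$-weight $\cc$, we are done.
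\end{proof}

\section{Peaking subalgebras}\label{sec:peak}

For a non-unital algebra, $I(A)$ and $\ol A$ are defined by adjoining a unit. This operation preserves all our hypotheses. We therefore assume from now on that algebras and inclusions are unital, except of course for ideals and hereditary subalgebras. We abbreviate ``unital completely positive'' to u.c.p., and keep the same symbol for a map and for its matrix amplifications.

The injective $\cs$-algebra $I(A)\supseteq A$ has two basic properties~\cite{Hamana79}. It is \emph{minimal}: no proper injective operator subsystem contains $A$. It is \emph{essential}: a u.c.p.\ map defined on $I(A)$ is completely isometric as soon as it is so on $A$.

\begin{defi}
We say that a subalgebra $A\se B$ \textbf{peaks} in $B$ if for every positive $y\in B$ of norm one and every $\eps>0$ there is a positive $a\in A$ of norm one with $\|(1-y)a\|<\eps$. It \textbf{peaks completely} if $M_n(A)$ peaks in $M_n(B)$ for all $n$.
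\end{defi}

\begin{lem}\label{lem:ess}
Let $A\se B$. Suppose that every u.c.p.\ map $\Phi\colon B\to I(A)$ fixing $A$ preserves the norm of the positive elements of $M_n(B)$, for all $n$. Then the identity of $A$ extends to a $*$-isomorphism $I(B)\to I(A)$. In particular $A\se B\se I(A)$.

The assumption holds if $A$ peaks completely in $B$.
\end{lem}

\begin{proof}
By injectivity, there is a u.c.p.\ map $\Phi\colon I(B)\to I(A)$ fixing $A$. Applying the assumption to $\|y\|\pm y$, we see that $\Phi$ preserves the norm of every self-adjoint $y\in M_n(B)$. Using off-diagonal $2\times2$ matrices, it follows that $\Phi$ is completely isometric on $B$, and hence on $I(B)$. Its image is injective and contains $A$, so it is all of $I(A)$. A unital complete isometry between $\cs$-algebras that is onto is a $*$-isomorphism.

For the last statement, note that $A$ lies in the multiplicative domain of $\Phi$. Given $y\in M_n(B)$ and $a\in M_n(A)$ as in the definition, we get
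$\|\Phi(y)\|\geq\|\Phi(y)a\|=\|\Phi(ya)\|>1-\eps$.
\end{proof}

Peaking is a convenient form of a classical notion. One says that $A$ is \textbf{order dense} in $B$ if every self-adjoint $y\in B$ is the least upper bound of the self-adjoint elements of $A$ below it. By~\cite[\S3]{Hamana81}, there is a monotone complete $\cs$-algebra $\ol A$ in which $A$ is order dense and which is the monotone closure of $A$. It is unique up to an isomorphism fixing $A$, and $A\se\ol A\se I(A)$.

\begin{lem}\label{lem:dense}
If $A$ is order dense in $B$, then it peaks in $B$.
\end{lem}

\begin{proof}
Let $y\in B$ be positive of norm one and let $\delta>0$. Since $y\not\leq1-\delta$, there is a self-adjoint $c\in A$ with $c\leq y$ and $c\not\leq1-\delta$. Functional calculus on $c$ provides a positive $a\in A$ of norm one with $a(1-c)a\leq\delta$. Then
$\|(1-y)a\|^2\leq\|a(1-y)a\|\leq\delta$.
\end{proof}

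\section{There is only one envelope}

Throughout this section, $A$ is separable, prime and antiliminal, and $M=\ol A$. Our goal is to construct a copy of $\CAR$ which peaks completely in $M$.

Being monotone complete, $M$ is an $\mathrm{AW}^*$-algebra. Thus it has support projections and polar decompositions, and Murray--von Neumann equivalence $\sim$ is additive over arbitrary orthogonal families~\cite{Berberian}. For projections, we write
\begin{equation*}
q\leq_\eps p\quad\text{if}\quad\|(1-p)q\|\leq\eps.
\end{equation*}
Notice that $r\leq_\delta q\leq_\eps p$ implies $r\leq_{\delta+\eps}p$.

Let $a$ run through a countable dense set of positive elements of norm one in $A$, and enumerate as $d_1,d_2,\ldots$ the support projections of the elements $(a-\frac12)_+$. Such a projection is of the form $ah$ with $\|h\|\leq2$. Therefore Lemma~\ref{lem:dense} implies:
\begin{equation}\label{eq:D}
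\text{for every projection $p\neq0$ and every $\eps>0$, there is $j$ with $d_j\leq_\eps p$.}
\end{equation}

Property~\eqref{eq:D} allows us to exhaust a projection in countably many steps while retaining a free choice at each step. Given a projection $r\neq0$ and an index $j$, define a non-zero projection $r[j]\leq r$ as follows. If $d_j\leq_{1/4}r$, then $\|rd_jr\|\geq15/16$ and we let $r[j]$ be the support of $(rd_jr-\frac34)_+$. In that case $r[j]\leq_{1/2}d_j$. Otherwise we put $r[j]=r$.

\begin{lem}\label{lem:exhaust}
Let $p$ be a projection. Choose projections $p_1,p_2,\ldots$ successively as follows: with $r_j=p-\sum_{i<j}p_i$, take any $0\neq p_j\leq r_j[j]$ if $r_j\neq0$, and $p_j=0$ otherwise. Then $\sum_jp_j=p$.
\end{lem}

\begin{proof}
Suppose $r=p-\sum_jp_j\neq0$ and choose $j$ with $d_j\leq_{1/4}r$. Then $d_j\leq_{1/4}r_j$, so that $p_j\leq_{1/2}d_j$ and hence $p_j\leq_{3/4}r$. This is absurd since $p_j$ is non-zero and orthogonal to $r$.
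\end{proof}

The next lemma is essentially known and goes back to Wright~\cite{Wright}; we include the short proof.

\begin{lem}\label{lem:III}
$M$ has no minimal projection, and any two non-zero projections of $M$ are equivalent. In particular $M_n(M)\cong M$ for all $n$.
\end{lem}

\begin{proof}
Suppose that $p$ is minimal and take $d_j\leq_{1/2}p$. Then $d_j$ is equivalent to a subprojection of $p$, so that $d_jMd_j=\CC d_j$. The corresponding element $(a-\frac12)_+$ thus generates a one-dimensional hereditary subalgebra of $A$, which is excluded.

Let now $p,q\neq0$. By Lemma~\ref{lem:dense}, there are positive $a,b\in A$ of norm one such that $(1-p)a$ and $(1-q)b$ have norm at most $1/8$. Since $A$ is prime, there is $x$ of norm one in $(a-\frac12)_+A(b-\frac12)_+$. Then $(1-p)x$ and $x(1-q)$ have norm at most $1/4$, whence $pxq\neq0$. By polar decomposition, $p$ and $q$ have equivalent non-zero subprojections.

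We can therefore run Lemma~\ref{lem:exhaust} for $p$ and for $q$ simultaneously, choosing $p_j\sim q_j$ at each step. As there is no minimal projection, we can keep both remainders non-zero throughout. It follows that $p=\sum p_j\sim\sum q_j=q$.

Finally, $1$ is a sum of $n$ orthogonal projections equivalent to $1$, which gives $M_n(M)\cong M$.
\end{proof}

Here is the main step. It is in the spirit of Glimm's construction of UHF subquotients~\cite{Glimm}, but the abundance of projections in $M$ lets us obtain honest subalgebras.

\begin{lem}\label{lem:glimm}
Let $N\se M$ be a full matrix algebra, $p\in M$ a non-zero projection and $\eps>0$. There is a full matrix algebra $N\se N'\se M$, with $N'\cong N\otimes M_{2^t}$ for some $t\geq1$, which contains a non-zero projection $q\leq_\eps p$.
\end{lem}

\begin{proof}
Let $(e_{ij})$ be matrix units for $N$ and put $e=e_{11}$. Choose $w\in M$ with $w^*w=e$ and $ww^*=p$. The elements $b_i=e_{1i}w$ lie in $eMe$ and satisfy
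\begin{equation*}
w=\sum_ie_{i1}b_i,\qquad\sum_ib_i^*b_i=e.
\end{equation*}
Let $V$ be their linear span.

If $f\neq0$ is a projection and $h$ is self-adjoint, then a suitable non-zero spectral projection $f'\leq f$ of $fhf$ makes $f'hf'$ as close as we wish to a multiple of $f'$. Such an estimate persists for all subprojections of $f'$. Applying this repeatedly to real and imaginary parts, we obtain a decreasing sequence of non-zero projections $f_n\leq e$ and a positive semi-definite form on $V$ such that
\begin{equation*}
\big\|f_nv^*v'f_n-\langle v',v\rangle f_n\big\|\longrightarrow0\qquad(v,v'\in V).
\end{equation*}
Let $v_1,\ldots,v_m\in V$ be an orthonormal basis modulo the null vectors of the form, and write $b_i\equiv\sum_l\alpha_{il}v_l$ modulo null vectors. Then $\sum_{i,l}|\alpha_{il}|^2=\sum_i\langle b_i,b_i\rangle=1$.

Take $f=f_n$ for $n$ large. The row $R=(v_1f,\ldots,v_mf)$ has $R^*R$ close to $f\otimes1_m$. The entries $u_l\in eMf$ of $R(R^*R)^{-1/2}$ are therefore close to $v_lf$, and they satisfy $u_l^*u_{l'}=\delta_{ll'}f$. Thus, for $n$ large enough,
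\begin{equation*}
w'=\sum_{i,l}\alpha_{il}\,e_{i1}u_l\qquad\text{satisfies}\qquad w'^*w'=f,\quad\|w'-wf\|\leq\eps.
\end{equation*}
All this remains true if we replace $f$ by a non-zero proper subprojection $f'$ and $u_l$ by $u_lf'$. Hence we can assume $\sum_lu_lu_l^*\neq e$.

Choose $t$ with $2^t>m$. By Lemma~\ref{lem:III}, we can complete $u_1,\ldots,u_m$ to a family of $2^t$ partial isometries with initial projection $f$ whose ranges are orthogonal and sum to $e$. The elements $e_{i1}u_lu_{l'}^*e_{1j}$ are then matrix units for an algebra $N'$ of the required form. It contains the non-zero projection $q=w'w'^*$. Since $(1-p)w=0$, we have $\|(1-p)q\|=\|(1-p)w'\|\leq\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:env}]
Since $M_n(M)\cong M$, property~\eqref{eq:D} and Lemma~\ref{lem:glimm} hold in $M_n(M)$ as well. Moreover, a full matrix subalgebra of $M_n(M)$ containing $M_n(N)$ is of the form $M_n(N')$.

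Enumerate all triples $(n,d,\eps)$, where $d$ belongs to the countable family given by~\eqref{eq:D} for $M_n(M)$ and $\eps>0$ is rational. Starting from $N_0=\CC$, we use Lemma~\ref{lem:glimm} to build $N_0\se N_1\se\cdots$ in $M$ such that, for the $k$-th triple, $M_n(N_k)$ contains a non-zero projection $q\leq_\eps d$. The norm closure $B$ of $\bigcup_kN_k$ is isomorphic to $\CAR$ and has the following property:
\begin{equation}\label{eq:B}
\parbox{0.8\linewidth}{for every non-zero projection $p\in M_n(M)$ and every $\eps>0$, there is a non-zero projection $q\in M_n(B)$ with $q\leq_\eps p$.}
\end{equation}
Applying~\eqref{eq:B} to spectral projections, we see that $B$ peaks completely in $M$. Thus $I(B)\cong I(M)$ by Lemma~\ref{lem:ess}. On the other hand $I(M)=I(A)$ because $A\se M\se I(A)$. We conclude that
\begin{equation*}
I(A)\cong I(\CAR).
\end{equation*}

It remains to show that $M$ is the regular monotone completion of $B$. We begin with order density. Let $x,y\in M$ be self-adjoint and suppose that $y$ dominates all self-adjoint elements of $B$ below $x$, but that $x\not\leq y$. Cutting down twice by spectral projections, we find a projection $p\neq0$, a real number $\lambda$ and $\delta>0$ with $pxp\geq(\lambda+2\delta)p$ and $pyp\leq(\lambda-2\delta)p$. By~\eqref{eq:B}, there is a non-zero projection $q\in B$ with
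\begin{equation*}
qxq\geq(\lambda+\delta)q,\qquad qyq\leq(\lambda-\delta)q.
\end{equation*}
The first inequality implies that $b=\lambda q-C(1-q)$ is below $x$ when $C$ is large enough. Then $b\leq y$, which contradicts the second inequality.

Finally, let $p\in M$ be a projection and $\delta>0$. We run Lemma~\ref{lem:exhaust} with the following choices. If $r_j\neq0$, take a non-zero projection $q_j\in B$ with $q_j\leq_\eps r_j[j]$, and let $p_j$ be the range projection of $r_j[j]\,q_j$. For $\eps$ small enough we have $\|p_j-q_j\|\leq2^{-j}\delta$. If $r_j=0$, take $p_j=q_j=0$. The partial sums of $\sum_jq_j$ form a bounded increasing sequence in $B$, and its supremum lies between $p-\delta$ and $p+\delta$. Hence the monotone closure of $B$, which is norm closed, contains all projections of $M$. It is therefore $M$, and $\ol A\cong\ol{\CAR}$.
\end{proof}

\section{Nuclear algebras inside the envelope}

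We shall use that $\OO$ is nuclear, has real rank zero and is isomorphic to $M_n(\OO)$. Its norm ultrapower $Q$ along a free ultrafilter on $\mathbf{N}$ is simple, and the relative commutant of any separable subset of $Q$ contains a unital copy of $\OO$; see~\cite{Rordam}. We also need three deeper results.

\begin{enumerate}[(A)]
\item \emph{Excision.} If $A$ is prime and antiliminal, its pure states are weak-$*$ dense in its state space~\cite[11.2.4]{Dixmier}. If $A$ is moreover separable, it follows from~\cite[\S2]{AAP} that for every state $\varphi$ there are positive $c_j\in A$ of norm one with $\|c_jxc_j-\varphi(x)c_j^2\|\to0$ for all $x\in A$.

\item \emph{Uniqueness.} If $E$ is separable and exact, any two unital injective nuclear $*$-homomorphisms $E\to Q$ are approximately unitarily equivalent. This is due to Kirchberg, see~\cite[\S1]{KP}. It is the case of the target $Q$ in the uniqueness theorem for nuclear $\OO$-stable homomorphisms~\cite[\S3]{Gabe}.

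\item \emph{Embedding.} Let $X$ be compact metrisable. A separable unital continuous $\cont(X)$-algebra which is exact as a $\cs$-algebra admits a unital $\cont(X)$-linear embedding into $\cont(X,\OO)$; see~\cite{Blanchard} and Kirchberg's appendix to it. When $X$ is a point, this is Kirchberg's embedding theorem.
\end{enumerate}

The heart of the matter is that an arbitrarily small perturbation of an embedding makes $A$ peak at any given element. This may be compared with the homogeneity theorem for pure states of Kishimoto--Ozawa--Sakai~\cite{KOS}, where one also moves states by almost central unitaries.

\begin{prop}\label{prop:move}
Let $A\se\OO$ be prime and antiliminal. Let $y\in M_n(\OO)$ be positive of norm one, $S\se A$ finite and $\eps>0$. Then there are a unitary $u\in\OO$ and a positive $a\in M_n(A)$ of norm one such that
\begin{equation*}
\|uxu^*-x\|<\eps\quad(x\in S),\qquad\|(1-y)\,uau^*\|<\eps,
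\end{equation*}
where $u$ acts diagonally on matrices.
\end{prop}

\begin{proof}
It suffices to treat $n=1$. Indeed, we can apply that case to $M_n(A)\se M_n(\OO)\cong\OO$ after adding the scalar matrix units to the finite set. A unitary that almost commutes with these is close to a unitary of the form $1_n\otimes u$.

\smallskip
We start with a consequence of real rank zero. If $c\in\OO$ is positive of norm one and $\delta>0$, there are a projection $r\neq0$ and a positive $b\in\cs(c)$ of norm one with
\begin{equation}\label{eq:rr0}
\|(1-c)r\|<\delta,\qquad\|(1-r)b\|<\delta.
\end{equation}
To see this, take $b=f(c)$, where $0\leq f\leq1$ is continuous, $f(1)=1$ and $f$ vanishes below $1-\delta/2$. Approximate $c$ closely by a self-adjoint element with finite spectrum, and let $r$ be the spectral projection of the latter for $[1-\delta/2,\infty)$.

Choose a state $\psi$ of $\OO$ with $\psi(y)=1$, and let $\varphi$ be its restriction to $A$. Apply~(A) to $\psi$, then~\eqref{eq:rr0} to each $c_j$ with $\delta=1/j$. We obtain a non-zero projection $q\in Q$ with $qxq=\psi(x)q$ for all $x\in\OO$. In particular
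\begin{equation*}
(1-y)q=0,\qquad qxq=\varphi(x)q\quad(x\in A).
\end{equation*}
Next, do the same for the state $\varphi$ of $A$. This gives a non-zero projection $e\in Q$ and an element $b\in Q$, represented by positive elements $b_j\in A$ of norm one, such that
\begin{equation*}
eb=b,\qquad exe=\varphi(x)e\quad(x\in A).
\end{equation*}
We shall move $e$ to $q$ while almost fixing $A$.

\smallskip
Let $(\pi,\HH,\xi)$ be the GNS triple of $\varphi$ and let $\KK$ denote the compact operators on $\HH$. Consider the separable $\cs$-algebra
\begin{equation*}
E=\big\{(\pi(x)+k,\,x):x\in A,\ k\in\KK\big\}\ \se\ \mathcal{B}(\HH)\oplus A.
\end{equation*}
It contains $\KK$ as an ideal and $A$ as a subalgebra, and there is a retraction $s\colon E\to A$ with kernel $\KK$.

Let $r$ be either $q$ or $e$. We have $(x'r)^*(xr)=\langle\pi(x)\xi,\pi(x')\xi\rangle\,r$ for $x,x'\in A$. Hence there is an injective $*$-homomorphism $\kappa_r\colon\KK\to Q$ which sends the rank one operator $\langle\,\cdot\,,\pi(x')\xi\rangle\pi(x)\xi$ to $xrx'^*$. It satisfies $x\,\kappa_r(k)=\kappa_r(\pi(x)k)$. Therefore
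\begin{equation*}
\rho_r\colon E\longrightarrow Q,\qquad\rho_r(\pi(x)+k,\,x)=x+\kappa_r(k)
\end{equation*}
is a unital $*$-homomorphism. It is the identity on $A$ and maps the projection onto $\CC\xi$ to $r$.

The map $\rho_r$ is injective. Indeed, $A\cap\kappa_r(\KK)$ is an ideal of $A$ which is isomorphic to an algebra of compact operators, so it vanishes since $A$ is antiliminal. Thus $x+\kappa_r(k)=0$ forces $x=0$ and then $k=0$.

The map $\rho_r$ is also nuclear. Let $(h_i)$ be an approximate unit of $\KK$ which is quasi-central in $E$. For $z\in E$ we have $z-s(z)\in\KK$, and hence
\begin{equation*}
z=\lim_i\Big(h_i^{1/2}zh_i^{1/2}+(1-h_i)^{1/2}s(z)(1-h_i)^{1/2}\Big).
\end{equation*}
After applying $\rho_r$, the first term is a completely positive map of $z$ which factors through $\KK$. The second is one which factors through $\OO$. Both are therefore nuclear, and so is $\rho_r$. In particular $E$ is nuclearly embeddable, hence exact.

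\smallskip
By~(B), there is a unitary $u\in Q$ with $\|uxu^*-x\|<\eps$ for $x\in S$ and $\|ueu^*-q\|<\eps$. Since $eb=b$ and $(1-y)q=0$, we obtain
\begin{equation*}
\|(1-y)\,ubu^*\|\leq\|(1-y)\,ueu^*\|<\eps.
\end{equation*}
Represent $u$ by a sequence of unitaries $u_j\in\OO$. For a suitable $j$, the elements $u_j$ and $a=b_j$ are as required.
\end{proof}

For a prime algebra, Theorem~\ref{thm:ozawa} now follows from Baire's theorem. To cover the general case, we first spread $A$ over a compact space in such a way that densely many fibres are prime and antiliminal.

Let $A$ be separable and antiliminal. Recall that its primitive spectrum $\Prim(A)$ is a Baire space and that the functions $\wh a(P)=\|a+P\|$ are lower semi-continuous~\cite[\S3]{Dixmier}.

\begin{lem}\label{lem:meagre}
The set of $P\in\Prim(A)$ such that $A/P$ is not antiliminal is meagre.
\end{lem}

\begin{proof}
For $b\in A$ positive, let $T_b$ be the set of $P$ such that $b\notin P$ and $bAb$ is commutative modulo $P$. It is the intersection of an open set with a closed set. Suppose that it contains a non-empty open set, corresponding to an ideal $J$. Then $\ol{bJb}$ is a non-zero commutative hereditary subalgebra, which is impossible. Hence $T_b$ is nowhere dense.

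If $A/P$ is not antiliminal, then in a faithful irreducible representation it contains a projection of rank one. If $a\in A$ is positive and $a+P$ is within $1/4$ of that projection, then $b=(a-\frac12)_+$ has rank one in this representation, so that $P\in T_b$. Countably many elements $a$ suffice for all $P$.
\end{proof}

Let $\mathscr U$ be the countable family of open sets $\{\wh a>t\}$, where $t$ is rational and $a$ ranges over a countable dense subset of $A$. Let $Y$ be the set of those $P\in\Prim(A)$ which lie on the frontier of no member of $\mathscr U$ and for which $A/P$ is antiliminal. By Lemma~\ref{lem:meagre}, $Y$ is dense.

The sets $U\cap Y$, for $U\in\mathscr U$, are clopen in $Y$. We define $X$ as the Stone space of the Boolean algebra that they generate. It is compact, metrisable and totally disconnected, and there is a canonical continuous map $Y\to X$ with dense image. If $A$ is prime, then every non-empty open subset of $\Prim(A)$ is dense, and so $X$ is a point.

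On $Y$, each $\wh a$ is a uniform limit of step functions for this Boolean algebra. It thus defines a continuous function on $X$, still denoted by $\wh a$. For each $x\in X$, the map $a\mapsto\wh a(x)$ is a non-zero $\cs$-seminorm on $A$.

\begin{proof}[Proof of Theorem~\ref{thm:ozawa}]
Let $N=\cont(X,\OO)$. Let $\mathscr E$ be the set of unital $*$-homomorphisms $\theta\colon A\to N$ such that
\begin{equation*}
\|\theta(a)(x)\|=\wh a(x)\qquad(a\in A,\ x\in X).
\end{equation*}
They are all injective, since $Y$ is dense in $\Prim(A)$. The topology of pointwise norm convergence makes $\mathscr E$ a Polish space.

It is non-empty. Indeed, the above seminorms define a continuous field of quotients of $A$ over $X$. Its algebra of continuous sections is a quotient of $\cont(X)\otimes A$, and exactness passes to quotients. We can thus apply~(C), and a $\cont(X)$-linear embedding of continuous fields is isometric on each fibre.

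Given $y\in M_n(N)$ positive of norm one and $0<\eps<1$, let $\mathscr E(y,\eps)$ be the set of $\theta\in\mathscr E$ for which there is a positive $c\in M_n(A)$ of norm one with $\|(1-y)\theta(c)\|<5\eps$. This set is open. We claim that it is dense.

\smallskip
Let $\theta\in\mathscr E$, let $S\se A$ be finite and $0<\delta<\eps$. Choose $P\in Y$ whose image $x\in X$ satisfies $\|y(x)\|>1-\eps$. Evaluation at $x$ embeds the prime antiliminal algebra $A/P$ into $\OO$. Apply Proposition~\ref{prop:move} to this embedding and to $y(x)/\|y(x)\|$. We obtain a unitary $u\in\OO$ and, after lifting, a positive contraction $a\in M_n(A)$ which has norm one modulo $M_n(P)$, such that
\begin{equation*}
\|u\,\theta(z)(x')\,u^*-\theta(z)(x')\|<\delta\quad(z\in S),\qquad
\big\|(1-y(x'))\,u\,\theta(a)(x')\,u^*\big\|<2\eps
\end{equation*}
hold for $x'=x$. By continuity, they hold for all $x'$ in a clopen neighbourhood $V$ of $x$. Define $\theta'\in\mathscr E$ by conjugating $\theta$ with $u$ on $V$ and leaving it unchanged elsewhere. Then $\theta'$ is within $\delta$ of $\theta$ on $S$.

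There is an open neighbourhood $U$ of $P$ in $\Prim(A)$ such that $U\cap Y$ is mapped into $V$. Let $J$ be the ideal of $A$ corresponding to $U$. For $z\in J$, the function $\wh z$ vanishes on a dense subset of the open set $X\setminus V$, hence on all of it. Thus $\theta'(J)$ is supported on $V$.

Since $J\not\se P$ and $A/P$ is prime, there is a positive element $c$ of norm one in
\begin{equation*}
(a-\tfrac12)_+\,M_n(J)\,(a-\tfrac12)_+.
\end{equation*}
It can be written $c=ah$ with $\|h\|\leq2$. Therefore $(1-y)\theta'(c)$ has norm at most $4\eps$ on $V$, and it vanishes outside $V$. This shows $\theta'\in\mathscr E(y,\eps)$ and proves the claim.

\smallskip
Let now $n$ be arbitrary, $\eps$ rational, and let $y$ range over a countable dense set of positive elements of norm one in $M_n(N)$. By Baire's theorem, some $\theta$ belongs to all the sets $\mathscr E(y,\eps)$. Then $\theta(A)$ peaks completely in $N$, and Lemma~\ref{lem:ess} gives $A\se N\se I(A)$.
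\end{proof}

\section{The completion is not the envelope}

By Theorem~\ref{thm:env}, it is enough to prove Proposition~\ref{prop:notinj} for $A=\CAR$. If $\ol A$ were injective it would coincide with $I(A)$, and $A$ would peak in $I(A)$ by Lemma~\ref{lem:dense}. We shall construct an algebra $A\se B\se I(A)$ in which $A$ does not peak. The idea is that a perturbation of small rank hardly affects a trace, whilst it can change a given vector state completely.

\begin{proof}[Proof of Proposition~\ref{prop:notinj}]
We define inductively matrix algebras $A_m$, finite sets $\Omega_m$ and embeddings between the algebras $B_m=\cont(\Omega_m,A_m)$. Start with $A_0=\CC$ and $\Omega_0=\{0,1\}$.

Suppose $A_m=M_k$ and put $\ell=k|\Omega_m|$. By a \emph{resolution} in $M_d$ we mean a family $\omega=(\omega_x)_{x\in\Omega_m}$ of orthogonal projections with sum $1$. Choose a power of two $d$ and a resolution $\omega^0$ in $M_d$ all of whose members have rank at least $2^{m+1}\ell$. Let $\Sigma$ be the set of resolutions $\omega$ such that each $\omega_x-\omega^0_x$ has rank at most $\ell$. Let $\Omega_{m+1}$ be a finite subset of $\Sigma$ which is $2^{-m-2}$-dense for the distance $\sum_x\|\omega_x-\omega'_x\|$. Put $A_{m+1}=A_m\otimes M_d$ and embed $B_m$ into $B_{m+1}$ by
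\begin{equation*}
y(\omega)=\sum_{x\in\Omega_m}y(x)\otimes\omega_x\qquad(\omega\in\Omega_{m+1}).
\end{equation*}
This map is injective because no $\omega_x$ vanishes, and it extends the embedding $A_m\to A_{m+1}$ of the constant functions. In the limit we obtain $A=\CAR\se B$.

\smallskip
We first check the assumption of Lemma~\ref{lem:ess}. Let $\Phi\colon B\to I(A)$ be a u.c.p.\ map fixing $A$, and let $y\in M_n(B_m)$ be positive of norm one. Choose $x\in\Omega_m$ and a state $\chi$ of $M_n(A_m)$ with $\chi(y(x))=1$. Let $\tau$ be the state of $M_d$ given by the normalised trace on the range of $\omega^0_x$. The rank condition implies that
\begin{equation*}
(\chi\otimes\tau)(y(\omega))\geq\tau(\omega_x)\geq1-2^{-m-1}\qquad(\omega\in\Omega_{m+1}).
\end{equation*}
Viewed as a u.c.p.\ map $M_n(A_{m+1})\to A_{m+1}$, the state $\chi\otimes\tau$ has the form $z\mapsto\sum_iv_i^*zv_i$, where the $v_i$ are columns over $A_{m+1}$ with $\sum_iv_i^*v_i=1$. Thus $\sum_iv_i^*yv_i\geq1-2^{-m-1}$ in $B$. Applying $\Phi$ gives $\|\Phi(y)\|\geq1-2^{-m-1}$. Since $m$ can be taken arbitrarily large, $\|\Phi(y)\|=1$. By density and Lemma~\ref{lem:ess}, we have $B\se I(A)$.

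\smallskip
Let now $p\in B_0$ be the characteristic function of $\{1\}$. We claim that for every $m$ and every unit vector $\xi$ in the space on which $A_m$ acts, there is $\omega\in\Omega_m$ with
\begin{equation}\label{eq:jam}
\langle p(\omega)\xi,\xi\rangle\leq\tfrac12-2^{-m-1}.
\end{equation}
This is clear for $m=0$. Assume it for $m$ and let $\xi=\sum_i\lambda_i\,\xi_i\otimes\eta_i$ be the Schmidt decomposition of a unit vector of $\CC^k\otimes\CC^d$; it has at most $k$ terms. Choose $x_i\in\Omega_m$ satisfying~\eqref{eq:jam} for $\xi_i$.

The vectors $\omega^0_x\eta_i$ span an $\omega^0$-invariant subspace of dimension at most $\ell$ which contains the orthonormal vectors $\eta_i$. Modifying $\omega^0$ on this subspace only, we obtain $\omega\in\Sigma$ with $\omega_{x_i}\eta_i=\eta_i$ for all $i$. Then
\begin{equation*}
\Big\langle\sum_x\big(p(x)\otimes\omega_x\big)\xi,\xi\Big\rangle=\sum_i\lambda_i^2\,\langle p(x_i)\xi_i,\xi_i\rangle\leq\tfrac12-2^{-m-1}.
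\end{equation*}
Replacing $\omega$ by a nearby point of $\Omega_{m+1}$ costs at most $2^{-m-2}$, which proves the claim.

If $a\in A_m$ is positive of norm one, we apply~\eqref{eq:jam} to a unit vector fixed by $a$ and find $\|(1-p)a\|^2\geq1/2$. By density, the same holds for all positive $a\in A$ of norm one. Thus $A$ does not peak in $B$.
\end{proof}

\section{Back to pairs}

We recall the definitions from~\cite{Monod} for a discrete group $G$ and $H<G$. A compact $G$-space $Z$ is a \textbf{$(G,H)$-boundary} if $H$ fixes a measure on $Z$ and the $G$-orbit closure of every such measure contains all Dirac masses. The space $\bnd(G,H)$ is a $(G,H)$-boundary whose simplex of measures admits a continuous affine $G$-map to $\prob(Z)$ for every $(G,H)$-boundary $Z$. Moreover, the identity is the only continuous affine $G$-map from such a $\prob(Z)$ to itself~\cite[\S2]{Monod}.

It follows that a $(G,H)$-boundary $Z$ is isomorphic to $\bnd(G,H)$ as soon as there is a unital positive $G$-map $\cont(\bnd(G,H))\to\cont(Z)$.

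\begin{proof}[Proof of Proposition~\ref{prop:pair}]
Let $L=\SL_3(\QQ_p)$ and $K=\SL_3(\ZZ_p)$, and write $F=L/P$ with $P$ the upper triangular subgroup. Then $K$ acts transitively on $F$; let $\nu$ be its invariant probability measure. The group $G$ is dense in $L$ and $H=G\cap K$ is dense in $K$, so that $G/H=L/K$. Let $Z$ be the spectrum of $L^\infty(F)$. Measures on $Z$ are the same as means on $L^\infty(F)$.

The only $H$-invariant mean is $\nu$, by a well-known argument~\cite{Rosenblatt}. Namely, an invariant mean is a weak-$*$ limit of probability densities $f_i$ which are asymptotically invariant in $L^1$. The vectors $\sqrt{f_i}$ are then asymptotically invariant in $L^2$. Since $H$ has property~(T) and acts ergodically, $f_i$ tends to $1$ in $L^1$.

To see that $\ol{G\nu}$ contains all Dirac masses of $Z$, it suffices to show $\sup_{g\in G}(g\nu)(S)=1$ for every non-null $S\se F$. As $g\nu$ depends only on $gK$, we may let $g$ range over $L$. Identify the lower unipotent group $U$ with its conull orbit in $F$, and let $a$ be a diagonal matrix contracting $U$. The measures $a^j\nu$ form an approximate identity on $U$. Hence the functions $u\mapsto(ua^j\nu)(S)$ converge locally in measure to the characteristic function of $S$, and the supremum is indeed $1$. Thus $Z$ is a $(G,H)$-boundary.

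Finally, integrating against the translates of an $H$-fixed measure on $\bnd(G,H)$ gives the first of the unital positive $G$-maps
\begin{equation*}
\cont(\bnd(G,H))\longrightarrow\ell^\infty(G/H)=\ell^\infty(L/K)\se L^\infty(L)\longrightarrow L^\infty(L/P)=\cont(Z).
\end{equation*}
The last arrow is an $L$-equivariant conditional expectation, which exists because $P$ is amenable; see for instance~\cite{CM}. Therefore $Z\cong\bnd(G,H)$.
\end{proof}

Since $\nu$ has no atoms, every countable subset of $Z$ lies in a closed set of arbitrarily small measure. This justifies the statement made in the Introduction that $Z$ has no countable dense subset.

\begin{thebibliography}{99}

\bibitem{AAP} C.~A. Akemann, J.~Anderson and G.~K. Pedersen, \emph{Excising states of $\cs$-algebras}, Canad. J. Math. \textbf{38} (1986), 1239--1260.

\bibitem{BB} B.~Balcar and A.~B{\l}aszczyk, \emph{On minimal dynamical systems on Boolean algebras}, Comment. Math. Univ. Carolin. \textbf{31} (1990), 7--11.

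\bibitem{BK} A.~Bearden and M.~Kalantar, \emph{Topological boundaries of unitary representations}, Int. Math. Res. Not. (2021), 9425--9457.

\bibitem{Berberian} S.~K. Berberian, \emph{Baer $*$-rings}, Springer, 1972.

\bibitem{Blanchard} \'E.~Blanchard, \emph{Subtriviality of continuous fields of nuclear $\cs$-algebras}, with an appendix by E.~Kirchberg, J. Reine Angew. Math. \textbf{489} (1997), 133--149.

\bibitem{BKKO} E.~Breuillard, M.~Kalantar, M.~Kennedy and N.~Ozawa, \emph{$\cs$-simplicity and the unique trace property for discrete groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem{CM} P.-E. Caprace and N.~Monod, \emph{Relative amenability}, Groups Geom. Dyn. \textbf{8} (2014), 747--774.

\bibitem{Dixmier} J.~Dixmier, \emph{$\cs$-algebras}, North-Holland, 1977.

\bibitem{Furstenberg} H.~Furstenberg, \emph{Boundary theory and stochastic processes on homogeneous spaces}, Proc. Sympos. Pure Math. \textbf{26}, Amer. Math. Soc., 1973, 193--229.

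\bibitem{Gabe} J.~Gabe, \emph{A new proof of Kirchberg's $\OO$-stable classification}, J. Reine Angew. Math. \textbf{761} (2020), 247--289.

\bibitem{GJ} L.~Gillman and M.~Jerison, \emph{Rings of continuous functions}, Van Nostrand, 1960.

\bibitem{GTWZ} E.~Glasner, T.~Tsankov, B.~Weiss and A.~Zucker, \emph{Bernoulli disjointness}, Duke Math. J. \textbf{170} (2021), 615--651.

\bibitem{Glimm} J.~Glimm, \emph{Type I $\cs$-algebras}, Ann. of Math. \textbf{73} (1961), 572--612.

\bibitem{Hamana79} M.~Hamana, \emph{Injective envelopes of $\cs$-algebras}, J. Math. Soc. Japan \textbf{31} (1979), 181--197; \emph{Injective envelopes of operator systems}, Publ. Res. Inst. Math. Sci. \textbf{15} (1979), 773--785.

\bibitem{Hamana81} M.~Hamana, \emph{Regular embeddings of $\cs$-algebras in monotone complete $\cs$-algebras}, J. Math. Soc. Japan \textbf{33} (1981), 159--183.

\bibitem{Hamana85} M.~Hamana, \emph{Injective envelopes of $\cs$-dynamical systems}, T\^ohoku Math. J. \textbf{37} (1985), 463--487.

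\bibitem{KK} M.~Kalantar and M.~Kennedy, \emph{Boundaries of reduced $\cs$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017), 247--267.

\bibitem{KP} E.~Kirchberg and N.~C. Phillips, \emph{Embedding of exact $\cs$-algebras in the Cuntz algebra $\OO$}, J. Reine Angew. Math. \textbf{525} (2000), 17--53.

\bibitem{KOS} A.~Kishimoto, N.~Ozawa and S.~Sakai, \emph{Homogeneity of the pure state space of a separable $\cs$-algebra}, Canad. Math. Bull. \textbf{46} (2003), 365--372.

\bibitem{LS} K.~Li and E.~Scarparo, \emph{$\cs$-irreducibility of commensurated subgroups}, Pacific J. Math. \textbf{322} (2023), 369--380.

\bibitem{Monod} N.~Monod, \emph{Furstenberg boundaries for pairs of groups}, Ergodic Theory Dynam. Systems \textbf{41} (2021), 1514--1529.

\bibitem{Ozawa} N.~Ozawa, \emph{Boundaries of reduced free group $\cs$-algebras}, Bull. Lond. Math. Soc. \textbf{39} (2007), 35--38.

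\bibitem{Rordam} M.~R{\o}rdam, \emph{Classification of nuclear, simple $\cs$-algebras}, Encyclopaedia Math. Sci. \textbf{126}, Springer, 2002, 1--145.

\bibitem{Rosenblatt} J.~Rosenblatt, \emph{Uniqueness of invariant means for measure-preserving transformations}, Trans. Amer. Math. Soc. \textbf{265} (1981), 623--636.

\bibitem{SW} K.~Sait\^o and J.~D.~M. Wright, \emph{Monotone complete $\cs$-algebras and generic dynamics}, Springer, 2015.

\bibitem{SWW} D.~Sullivan, B.~Weiss and J.~D.~M. Wright, \emph{Generic dynamics and monotone complete $\cs$-algebras}, Trans. Amer. Math. Soc. \textbf{295} (1986), 795--809.

\bibitem{Wright} J.~D.~M. Wright, \emph{Wild $\mathrm{AW}^*$-factors and Kaplansky--Rickart algebras}, J. London Math. Soc. (2) \textbf{13} (1976), 83--89.

\end{thebibliography}

\end{document}
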